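\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\e}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\one}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\question}[1]{\par\vskip6pt{\it #1}\par\nobreak\vskip6pt}

\title{Surgery and rational homotopy of generalized complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

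\begin{document}

\begin{abstract}
We construct generalized complex structures on closed manifolds whose topology is prescribed in advance. In dimension $2n\ge10$ we prove a surgery theorem: every manifold of zero Euler characteristic that is obtained from a stably complex circle bundle by stably complex surgeries of codimension at least $n$ is generalized complex. The fundamental group is arbitrary and no stabilization is needed.

In dimension $2n\ge8$ we determine the rational cohomology rings of simply connected generalized complex manifolds with vanishing Chern numbers. They are exactly the simply connected Poincar\'e duality algebras with zero Euler characteristic and split intersection form.
\end{abstract}

\maketitle

\section*{Introduction}

Generalized complex structures were introduced by Hitchin \cite{Hi} and Gualtieri \cite{Gu} as a common extension of complex and symplectic structures. A manifold that carries one is almost complex, and the basic problem of the subject is to decide what else is required. In dimension four, Cavalcanti and Wensink \cite{CW} have found almost complex manifolds with no complex, symplectic or stable generalized complex structure. In higher dimensions no further obstruction is known.

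On the side of existence, Cavalcanti's thesis \cite{Ca} treats symplectic fibrations, Lie groups and nilmanifolds. Later examples come from logarithmic transformations of symplectic manifolds \cite{CG1,To} and from the theory of stable structures \cite{CG2,CKW}. In these constructions the geometry comes first and one identifies the manifold afterwards. Here we go in the other direction. We address two questions, which correspond to two themes of \cite{Ca}: the supply of examples, and the influence of the geometry on the rational homotopy type.

\question{Which surgeries lead to generalized complex manifolds?}

Call a principal circle bundle {\it stably complex} if it has an invariant stable complex structure. Call a sequence of surgeries {\it stably complex} if the stable complex structure extends over its trace.

\begin{thmA}
Let $M$ be a closed connected manifold of dimension $2n\ge10$ with $\chi(M)=0$. If $M$ is obtained from the total space of a stably complex circle bundle by stably complex surgeries of codimension at least $n$, then $M$ admits a generalized complex structure.
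\end{thmA}

The surgeries need not respect the circle action, and they may take place in the middle dimension. As with positive scalar curvature \cite{GL}, the result is most easily applied as a bordism criterion (Theorem \ref{T:bordism}). It shows, for instance, that $M\times S^2$ is generalized complex for {\it every} closed almost complex manifold $M$ of dimension at least eight with $\chi(M)=0$.

\question{Which cohomology rings occur?}

A graded commutative algebra $A$ over $\Q$ is {\it simply connected} if $A^0=\Q$ and $A^1=0$. If $A$ satisfies Poincar\'e duality in dimension $2n$, we say that it is {\it split} if the pairing on $A^n$ has a Lagrangian subspace. This is automatic for odd $n$. For a manifold with $n$ even it means that the signature vanishes.

\begin{thmB}
Let $A$ be a simply connected rational Poincar\'e duality algebra of dimension $2n\ge8$. The following are equivalent:
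\begin{enumerate}
\item $A$ is the cohomology ring of a closed simply connected generalized complex manifold all of whose Chern numbers vanish;
\item $A$ is split and has zero Euler characteristic.
\end{enumerate}
\end{thmB}

The manifold can be chosen formal and parallelizable. More generally, we realize every simply connected rational homotopy type with such a cohomology ring that has a self-map of degree other than $0,\pm1$ (Theorem \ref{T:rational}). The closest earlier results are Sullivan's realization theorem for smooth manifolds \cite{Su} and its almost complex version \cite{Mi}, in which no integrability condition appears.

\question{What is left open?}

We do not settle whether every closed almost complex manifold of high dimension is generalized complex. Our construction uses a nowhere vanishing vector field, so the hypothesis $\chi=0$ is a limitation of the method. So are the bounds on dimension and codimension.

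\vskip6pt

The material is arranged in five sections. Section \ref{S:pure} gives a pointwise criterion for a closed 2-form and a family of functions to determine a generalized complex structure. In Section \ref{S:graph} we verify the criterion, by contact geometry, on manifolds covered by commuting local circle actions. Section \ref{S:surgery} is the core of the paper. There we rearrange such actions so that they survive surgeries which are in no way equivariant. Theorems A and B are proved in Sections \ref{S:bordism} and \ref{S:rational}. All our structures are untwisted, and of symplectic type on a dense open set.

\section{Pure Forms with Logarithmic Poles}\label{S:pure}

We use the description of generalized complex structures by differential forms (see \cite{Gu}, or \cite[Chapter 2]{Ca}). A pure form $\rho$ defines one if the Mukai pairing $(\rho,\bar\rho)$ vanishes nowhere and the Clifford annihilator of $\rho$ is closed under the Courant bracket. The latter holds wherever a nonzero multiple of $\rho$ is closed. The forms we use are of the kind studied by Cavalcanti, Klaasse and Witte \cite{CKW}.

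Fix $n\ge2$. Put $w_j=0$ for $1\le j\le n$ and $w_j=1$ for $n<j\le2n$. On $\R^2\oplus\C^{n-1}$, let $A,\Theta$ be the coordinate covectors of $\R^2$ and let $\tau_0$ be the standard K\"ahler form of $\C^{n-1}$. By a {\it jet} we mean a tuple $(\tau,z_j,\varphi_j)_{j\le2n}$ consisting of a real 2-form, complex numbers and complex covectors on this vector space.

\begin{definition}
For $0<\eta<1$, the compact set $\mc K_\eta$ consists of the jets with
$$\tau=\tau_0,\qquad \varphi_j=iz_j(A+w_j\Theta)+\lambda_j,$$
where the $\lambda_j$ are $(1,0)$-forms on $\C^{n-1}$, $|z_j|\le\eta^{-1}$, $|\lambda_j|\le\eta^{-1}$, and
$$\max\Big\{\max_{j\in I}|z_j|,\ \Big|\bigwedge_{j\in I}\lambda_j\Big|\Big\}\ge\eta
\qquad\text{for every nonempty }I\subset\{1,\dots,2n\}.$$
\end{definition}

\begin{proposition}\label{P:criterion}
Each $\mc K_\eta$ has a neighbourhood $\mc N$ with the following property. Let $\tau$ be a closed real 2-form and $f_1,\dots,f_{2n}$ complex functions on a manifold $X^{2n}$. If at every point $(\tau,f_j,df_j)$ lies in $\mc N$ with respect to some frame, then $X$ is generalized complex.
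\end{proposition}

\begin{proof}
For a skew bilinear form $c$ on $\C^{2n}$ put
$$F=f_1\cdots f_{2n},\qquad \Omega=\frac12\sum_{i,j}c_{ij}\frac{df_i}{f_i}\wedge\frac{df_j}{f_j},\qquad \rho=Fe^{\Omega+i\tau}.$$
Each $df_j/f_j$ occurs at most once in a nonzero wedge product. Hence $\rho$ is a polynomial in the jet $(\tau,f_j,df_j)$, and so is
$$P=|F|^2(\tau+\im\Omega)^n,$$
which is $(\rho,\bar\rho)$ up to a nonzero constant. Suppose that $P$ vanishes nowhere and that $df_j\ne0$ where $f_j=0$. On the dense set $\{F\ne0\}$ the form $\rho$ is pure and $\rho/F$ is closed. Purity and involutivity pass to the closure, so $\rho$ defines a generalized complex structure. It therefore suffices to find $c$ such that $P\ne0$ on $\mc K_\eta$.

Let $\one=(1,\dots,1)$ and $w=(w_j)$. Choose covectors $e_1,e_2$ on $\C^{2n}$ which restrict to the basis dual to $\one,w$. Let $a$ be a covector and $c'$ a skew form, both annihilating $\one$ and $w$. For small $t>0$ take
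$$c=c'+t\,(e_1+ie_2)\wedge a-it^2\,e_1\wedge e_2.$$
At a jet in $\mc K_\eta$ write $\ell=(\lambda_j/z_j)_j$. Then
$$\Omega=\tfrac12c(\ell,\ell)+iA\wedge c(\one,\ell)+i\Theta\wedge c(w,\ell)-c(\one,w)\,A\wedge\Theta .$$
Set $\Omega'=\frac12c'(\ell,\ell)$, $\gamma=a(\ell)$ and $\omega'=\tau_0+\im\Omega'$. The form $\tau+\im\Omega$ has three components. The one on $\C^{n-1}$ is $\omega'+O(t)$, the mixed one is $t(A\wedge\re\gamma-\Theta\wedge\im\gamma)+O(t^2)$, and the one on $\R^2$ is $t^2A\wedge\Theta$. Thus
$$P=nt^2\,A\wedge\Theta\wedge|F|^2\Big(\omega'^{\,n-1}+(n-1)\tfrac i2\gamma\wedge\bar\gamma\wedge\omega'^{\,n-2}\Big)+O(t^3).$$
This is an identity of polynomials, so it holds where some $z_j$ vanish, and the error is uniform on $\mc K_\eta$. Since $\Omega'$ has type $(2,0)$ and $\gamma$ has type $(1,0)$, the coefficient of $t^2$ is the volume form times
\begin{equation}\label{E:squares}
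\sum_{2p\le n-1}C_p\,|F\,\Omega'^{\,p}|^2+\sum_{2p+1\le n-1}C'_p\,|F\,\gamma\wedge\Omega'^{\,p}|^2,
\end{equation}
with positive constants $C_p$ and $C'_p$.

Let $I=\{j:z_j=0\}$. Then $\lambda_I=\bigwedge_{j\in I}\lambda_j\ne0$, so $|I|\le n-1$. The form of degree $|I|$ appearing in \eqref{E:squares} is $\lambda_I\prod_{j\notin I}z_j$ times the value of $c'^{\,p}$, or of $a\wedge c'^{\,p}$, on the standard basis of $\C^I$. The complement of $I$ contains indices of both weights, so every covector on $\C^I$ extends to one that annihilates $\one$ and $w$. For generic $a$ and $c'$ these values are therefore nonzero for all $I$ with $|I|\le n-1$. Then \eqref{E:squares} is positive on the compact set $\mc K_\eta$, and $P\ne0$ there for small $t$.
\end{proof}

\section{Graph Structures}\label{S:graph}

The 2-form of Proposition \ref{P:criterion} is degenerate along a plane, and the functions must rotate in both directions of that plane. One direction will be a Reeb field and the other will come from a circle action. A global action is too rigid for surgery, so we allow the circle to change across walls, as it does in a graph 3-manifold. What follows is a version of the polarized F-structures of Cheeger and Gromov \cite{ChG}.

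\begin{definition}
A {\it graph structure} on a closed manifold $X^{2n}$ consists of a manifold $U$ with a free circle action, a local diffeomorphism $p:U\to X$ and a smooth function $h:U\to\R$, subject to the following condition. Every $x\in X$ has a neighbourhood $O$, called a {\it chart}, with a free action of a torus $T^k$, $k\ge1$, and sections $\sigma_1,\dots,\sigma_k:O\to U$ of $p$ such that
\begin{enumerate}
\item $\sigma_i$ is equivariant for the $i$-th circle of $T^k$;
\item the functions $h_i=h\circ\sigma_i$ agree at $x$, and their differences are $T^k$-invariant;
\item on the rest of $p^{-1}(O)$, $h$ is smaller than $\max_ih_i\circ p$ by at least a positive constant.
\end{enumerate}
A point of $U$ is {\it active} if it maximizes $h$ in its fibre. The structure is {\it $r$-coloured} if $U=U_1\sqcup\dots\sqcup U_r$ and each $U_j$ has at most one active point in each fibre.
\end{definition}

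So a point of $X$ lies under several sheets of $U$, each with its own circle, and only the circles of the highest sheets are required to commute. We write $V_i$ for the generator of the $i$-th circle in a chart. An object on $X$ is {\it invariant} if every point has a chart in which it is $T^k$-invariant. A principal circle bundle has a 1-coloured graph structure.

\begin{remarks}
(i) We may replace $U$ by any invariant neighbourhood of the active points.

(ii) A $T^k$-invariant function with compact support in a chart is invariant on $X$. Hence there are invariant partitions of unity, metrics and connections.

(iii) Adding small generic functions of this kind to the $h_i$, we may assume that the forms $d(h_i-h_1)$, $1<i\le k$, are independent where the $h_i$ agree. We always do so. The set $S_k$ of points under exactly $k$ active points is then a submanifold of codimension $k-1$. It is fibred by torus orbits over a manifold $Z_k$ of dimension $2(n-k)+1$. The monodromy may permute the $k$ circles.

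(iv) If $\lambda$ is a complex vector bundle, a stable complex structure on $F\oplus\lambda$ can be deformed to the sum of one on $F$ and that of $\lambda$, relative to any closed set near which it is such a sum. For invariant data the deformation can be taken invariant: one works on the orbit spaces $Z_k$ in order of decreasing $k$.
\end{remarks}

\begin{theorem}\label{T:graph}
A closed manifold $X^{2n}$, $n\ge2$, with a graph structure and an invariant stable complex structure is generalized complex.
\end{theorem}

The proof occupies the rest of this section. We present $X$ as the boundary of a thin neighbourhood of a normal crossing divisor in a contact manifold, and then apply Donaldson's method \cite{Do} there.

\subsection{A Contact Thickening}
Let $\mc X\subset X\times\R$ be the set of pairs $(x,s)$ with $s\ge h$ on $p^{-1}(x)$. Over a chart it is cut out by the inequalities $y_i=s-h_i\ge0$. It is a manifold with corners, and we identify its corner of codimension $k$ with $S_k$. We lift the torus actions so that they preserve the $y_i$. Then $\mc X$ inherits an invariant stable complex structure near its boundary.

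\begin{lemma}\label{L:contact}
Near $\partial\mc X$ there is an invariant contact form $\alpha$ such that each $\mu_i=\alpha(V_i)$ is $y_i$ times a positive smooth function.
\end{lemma}

\begin{proof}
Let $\alpha$ be any invariant 1-form with $\mu_i$ as stated. It induces a 1-form $\alpha_k$ on $Z_k$. As $\iota_{V_i}d\alpha=-d\mu_i$, the contraction of $\alpha\wedge d\alpha^n$ with $V_1,\dots,V_k$ at a point of $S_k$ is a nonzero multiple of
$$dy_1\wedge\dots\wedge dy_k\wedge\alpha\wedge d\alpha^{n-k}.$$
So $\alpha$ is contact along $S_k$ if and only if $\alpha_k$ is contact. In that case the stable complex structure of $\alpha$ along $S_k$ is the sum of that of $\alpha_k$ and the complexification of the bundle spanned by the $V_i$.

We construct $\alpha$ by downward induction on $k$. Suppose that it is defined near the strata deeper than $S_k$ and induces the given stable complex structure there. Then $Z_k$ has a contact form outside a compact set. By Remark (iv) its stable complex structure extends over $Z_k$. Put $q=n-k$. The map $SO(2q+1)/U(q)\to SO/U$ is $(2q+1)$-connected, so this extension comes from an almost contact structure extending the given one.

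By the theorem of Borman, Eliashberg and Murphy \cite[Theorem 1.1]{BEM}, an almost contact structure which is contact near a closed set is homotopic, relative to that set, to a contact structure. (For $q=0$ there is nothing to prove.) We obtain a contact form $\alpha_k$ on all of $Z_k$. Near $S_k$ consider
$$\pi^*\alpha_k+\sum_iy_iA_i,$$
where $\pi$ is an invariant extension of the projection $S_k\to Z_k$ and $(A_i)$ is a connection. Patch it to the previous form with an invariant cut-off function. The result still induces $\alpha_k$ and has $\mu_i$ as required, so it is contact near $S_k$. An invariant homotopy of the stable complex structure completes the step.
\end{proof}

We now collapse the $i$-th circle along the face $\mu_i=0$, as in Lerman's contact cut \cite{Le}. Locally $\mc X$ is $T^k\times\R_{\ge0}^k\times\R^{2q+1}$, with coordinates $(\theta,\mu,b)$, and $\alpha$ is $\sum\mu_i\,d\theta_i$ plus a smooth form in $(\mu,b)$. The coordinates $z_i=\sqrt{\mu_i}\,e^{i\theta_i}$ and $b$ make the collapsed space a smooth manifold $\mc Y^{2n+1}$, on which $\alpha$ is a contact form. The image $D$ of $\partial\mc X$ is compact, is the union of the $Z_k$, and is locally $\{z_1\cdots z_k=0\}$.

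Let $R$ be the Reeb field and choose an invariant compatible complex structure on $\xi=\ker\alpha$. By invariance, the intersection of $\xi$ with the tangent space of any coordinate subspace $\{z_i=0,\ i\in I\}$ is complex, and along that subspace the $dz_i$, $i\in I$, are complex linear on $\xi$.

Let $E$ be the line bundle on $\mc Y$ with a section $s_D$ given locally by $z_1\cdots z_k$. Give it a Hermitian connection. Off $D$ put $u=s_D/|s_D|$ and define a real 1-form $\Theta$ by $\nabla u=i\Theta u$. Let $G=\prod_i\phi(\mu_i)$, where $\phi$ is nondecreasing, is a positive multiple of $\mu$ near $0$, and equals $1$ beyond a small value of $\mu$. Near a point of $Z_k$,
\begin{equation}\label{E:log}
\frac{dG}{2G}+i\Theta=\sum_{i=1}^k\frac{dz_i}{z_i}+\text{a smooth form}.
\end{equation}
For small $\e>0$ the hypersurface $X_\e=\{G=\e\}$ is a graph over $X$ in $\mc X$, so it is diffeomorphic to $X$. On it define
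$$W=\sum_i\nu_iV_i,\qquad H=TX_\e\cap\ker\alpha\cap\ker\Theta,$$
where the $\nu_i$ are proportional to $\phi'(\mu_i)/\phi(\mu_i)$ and add up to $1$.

\begin{lemma}\label{L:limit}
The fields $R$ and $W$ are tangent to $X_\e$ and lie in the kernel of $d\alpha|_{X_\e}$. If $\e\to0$ and $x_\e\in X_\e$ tends to $x\in Z_k$, then at $x_\e$
\begin{enumerate}
\item $W\to0$ in $T\mc Y$, $\Theta(W)\to1$, and $\Theta(R)$ is bounded independently of $x$;
\item a subsequence of the spaces $H$ converges to a complex hyperplane of $\xi_x$ that contains $\xi_x\cap T_xZ_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both fields annihilate every $\mu_i$, and $\iota_Wd\alpha=-\sum\nu_i\,d\mu_i$ is a multiple of $dG$. This gives the first claim. Let $\mu$ be the least of the $\mu_i$. Then $\nu_i=O(\mu/\mu_i)$ and $|V_i|=O(\sqrt{\mu_i})$, so $|W|=O(\sqrt\mu)$. The statements about $\Theta$ follow from \eqref{E:log}, since $R$ is smooth on $\mc X$. Finally, $H$ is the kernel of \eqref{E:log} on $\xi$. After multiplication by $\sqrt\mu$, that form subconverges to a nonzero combination of $dz_1,\dots,dz_k$.
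\end{proof}

\subsection{Approximately Holomorphic Functions}
Donaldson's method was carried over to contact manifolds by Ibort, Mart\'\i nez-Torres and Presas \cite{IMP}. We use the relative form due to Mohsen. Let $(Q,\omega,J,g)$ be almost K\"ahler and let $\mc L$ be a Hermitian line bundle of curvature $-i\omega$. Derivatives of sections of $\C^l\otimes\mc L^m$ are measured in the metric $mg$. A sequence $s_m$ of such sections is {\it asymptotically holomorphic} if it is bounded in $C^2$ and $\bar\partial s_m$ is $O(m^{-1/2})$ in $C^1$. A section $s$ is {\it $\eta$-transverse along} a subspace $F\subset T_xQ$ if $|s(x)|\ge\eta$ or $\nabla s|_F$ has a right inverse of norm at most $\eta^{-1}$.

\begin{theorem}[Mohsen {\cite[\S1]{Mo}}]\label{T:mohsen}
Let $T\subset Q$ be a compact submanifold, $s_m$ an asymptotically holomorphic sequence and $\delta>0$. There are $\eta>0$ and an asymptotically holomorphic sequence $t_m$ of $C^1$-norm at most $\delta$ such that, for large $m$, $s_m+t_m$ is $\eta$-transverse along the tangent spaces of $T$.
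\end{theorem}

\begin{proof}[Proof of Theorem \ref{T:graph}]
Let $Q=\R\times\mc Y$, with $\omega=d(e^t\alpha)$, $J\partial_t=R$, and $\mc L$ trivial with connection $d-ie^t\alpha$. We claim that there are $\eta>0$ and asymptotically holomorphic sections $s_j$ of $\mc L^m\otimes E^{-w_j}$, $1\le j\le2n$, such that every subfamily $(s_j)_{j\in I}$ is $\eta$-transverse along $\xi\cap TZ_k$ for every $k$.

Cover each $Z_k$ by finitely many small compact discs in the coordinate subspaces of codimension $2k$. Each disc lies in a small sphere of the same dimension, near which $E$ is trivial. Starting from zero, apply Theorem \ref{T:mohsen} near each sphere and for each $I$ in turn, and multiply the perturbation by a fixed cut-off function. Take each $\delta$ so small that the earlier transversality survives. This gives uniform transversality along $TZ_k$. Now $TZ_k$ is a real hyperplane of the complex space $\R\partial_t\oplus TZ_k$, and it contains the complex hyperplane $\xi\cap TZ_k$. The restrictions of a complex linear map to two such hyperplanes have right inverses of the same least norm \cite[\S2.1]{Mo}. As $\bar\partial s_j=O(m^{-1/2})$, the claim follows.

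On $X_\e$ put $\tau=m\,d\alpha$ and $f_j=s_j\otimes u^{w_j}$. These are functions, and
$$df_j=if_j(m\alpha+w_j\Theta)+\nabla s_j\otimes u^{w_j}.$$
Use the frame formed by $R/m$, $W$ and a basis of $H$ which is nearly unitary for $mg$. Fix $m$ and let $\e\to0$. By Lemma \ref{L:limit}, in any limit $\tau$ becomes $\tau_0$ and $df_j(W)$ becomes $iw_jf_j$. Also $df_j(R/m)=if_j+O(m^{-1/2})$, because $R/m$ has length $m^{-1/2}$. The forms $df_j|_H$ become bounded forms, of type $(1,0)$ up to $O(m^{-1/2})$, and every subfamily is $\eta$-transverse because the limit of $H$ contains $\xi\cap TZ_k$.

So every limit jet is within $O(m^{-1/2})$ of $\mc K_{\eta'}$, for some $\eta'$ independent of $m$. If we take $m$ large and then $\e$ small, Proposition \ref{P:criterion} applies to $X_\e\cong X$.
\end{proof}

\section{Surgery on Graph Structures}\label{S:surgery}

By Theorem \ref{T:graph} our problem is now topological. Paternain and Petean \cite[Theorem 5.14]{PP} showed that T-structures survive surgery on a sphere which is completely transversal to the orbits. The spheres we meet cross the walls, and in the middle dimension they may hit an orbit twice. We deal with them by introducing a new circle, which rotates about the sphere and overrides the old circles near it. Each new colour uses up one normal direction for later surgeries, so the colours have to be counted. We begin by doing all low-dimensional surgeries at the cost of a single colour.

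From now on $B$ is a connected CW complex with finite skeleta and $\zeta$ is a stable complex bundle over $B$. A {\it $B$-manifold} is a manifold with a map $f$ to $B$ and a stable isomorphism of its tangent bundle with $f^*\zeta$, as in \cite{Kr}. It has a stable complex structure. We say that a graph structure on it is {\it compatible} if this structure is homotopic to an invariant one. We use freely that surgeries on the interior of a $B$-manifold of dimension $2q+1$ make $f$ $q$-connected \cite[Theorem 1.2]{Wa3}.

\subsection{Low-dimensional Surgeries}

\begin{proposition}\label{P:low}
Let $n\ge3$ and let $N^{2n}$ be a closed $B$-manifold with a compatible free circle action. Then $N$ is $B$-bordant to a manifold $X$ with a compatible 2-coloured graph structure such that $X\to B$ is $(n-1)$-connected.
\end{proposition}

\begin{proof}
Let $K$ be the $(n-2)$-skeleton of $N\times\C P^\infty$. Let $a:K\to N$ be the projection and $\lambda$ the universal line bundle. There is a thickening $Z^{2n-3}$ of $K$ with stable tangent bundle $a^*TN-\lambda$ \cite[\S5]{Wa1}. By Hirsch's theorem the disc bundle $D(\lambda)$ over $Z$ immerses in $N/S^1$ in the homotopy class given by $a$. By general position, after shrinking towards $K$, it embeds. The lift $a$ trivializes $N$ over it, so $D(\lambda)\times S^1\subset N$.

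Rotation of the fibres of $\lambda$ is a second circle action on this set. It commutes with the first and is free off the zero section. By Remark (iv) we may assume that the stable complex structure there is the sum of one on $Z$ and that of $\lambda$, so that it is invariant under both circles. Let $I\subset S^1$ be an arc. By a homotopy which does not alter the stable complex structure, we make the $B$-structure on $D(\lambda)\times I$ a pull-back from $Z$.

Let $Z_0$ be $Z$ with an open collar removed. Using polar coordinates in $\lambda$, put
$$N_1=S(\lambda|_{Z_0})\times[\tfrac13,\tfrac23]\times I,\qquad N_0=N\setminus\operatorname{int}N_1.$$
Take $U_1=N$ with $h=0$. Take $U_2$ to be the interior of $(D(\lambda)\setminus Z)\times S^1$ with the second action. On $U_2$ let $h$ depend only on the point of $Z$ and the radius, be positive on $N_1$, and equal $-1$ outside a compact set. This is a 2-coloured graph structure in which only the second circle is active near $N_1$. That circle preserves $N_1$.

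The quotient $Y=N_1/S^1$ is a $(2n-1)$-manifold over $(B\times\C P^\infty,\zeta-\lambda)$. The circle bundle of $\lambda$ over any such manifold is a $B$-manifold with an invariant stable complex structure, and for $Y$ we recover $N_1$. Do surgeries on the interior of $Y$ until its map to $B\times\C P^\infty$ is $(n-1)$-connected. The circle bundle $N_1'$ over the result has an $(n-1)$-connected map to $B$. The manifold $X=N_0\cup N_1'$ is $B$-bordant to $N$ and has a compatible 2-coloured graph structure.

It remains to check connectivity. The inclusion $N_1\subset N$ is $(n-2)$-connected, being equivalent to the pull-back of $K\subset N\times\C P^\infty$ to $N\times S^\infty$. Since $N_1$ has a spine of dimension $n-1$, the inclusions $\partial N_1\subset N_1$ and $N_0\subset N$ are $n$-connected. Hence $(N_0,\partial N_1)$ is $(n-2)$-connected, and so is $(X,N_1')$. For $j\le n-2$, then, $\pi_jN_1'\to\pi_jX$ is onto and its composite with $\pi_jX\to\pi_jB$ is bijective. For $j=n-1$ the composite is onto. So $X\to B$ is $(n-1)$-connected.
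\end{proof}

\subsection{Engulfing a Submanifold}

\begin{lemma}\label{L:engulf}
Let $X^{2n}$ have an $r$-coloured graph structure and an invariant stable complex structure. Let $L\subset X$ be a closed framed submanifold of codimension $c\ge\max(n,r+2)$. Then $X$ has another graph structure, with an invariant stable complex structure homotopic to the given one, and an equivariant embedding
$$L\times D^{c-1}\times S^1\hookrightarrow S_1$$
whose restriction to $L\times D^{c-1}\times(\text{an arc})$ is isotopic to the framed tubular neighbourhood of $L$. If $c>n$, the new structure is $(r+1)$-coloured, and the last colour is the active one on the image.
\end{lemma}

\begin{proof}
{\it Step 1: position of $L$.} Let $X_j\subset X$ be the compact set over which the $j$-th colour is active, and $V_j$ the generator of its circle, defined near $X_j$. Since $\dim L\le2n-r-2$, the $V_j$ extend to vector fields which are independent along $L$. For the same reason this $r$-frame is homotopic to the one formed by the last $r$ vectors of the framing, the Stiefel manifold being $(2n-r-1)$-connected.

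The multi-compression theorem (\cite{RS}; see also \cite[Theorem 4.4.1]{EM}) says that a homotopy of fewer than $c$ independent normal vector fields, through independent fields, is realized by a $C^0$-small isotopy. So we may assume that the last $r$ framing vectors are $V_1,\dots,V_r$. After a further small perturbation, $L$ is transverse to each $S_k$ and the projections $L\cap S_k\to Z_k$ are self-transverse immersions.

Put $q=n-k$. If $c>n$, these projections map a manifold of dimension at most $q$ to one of dimension $2q+1$, so they are injective. If $c=n$, the source has dimension $q+1$ and $q\ge n-r\ge2$, so there are double points but no triple points.

{\it Step 2: the new sheet.} Let $\widehat L$ be the set of pairs $(l,x)\in L\times X$ with $x$ on the torus orbit of $l$. It is compact, and its projection to $X$ is locally injective and at most two-to-one. So the projection extends to a local diffeomorphism $p:U'\to X$ of a manifold $U'\supset\widehat L$. We shrink $U'$ towards $\widehat L$ whenever necessary. The local torus actions lift to $U'$, and $U'$ contains a copy $U''$ of a neighbourhood of $L$. Let $C\subset X$ be the compact set of double points of $\widehat L$. If $c>n$, then $C$ is empty and $U'$ is an open subset of $X$.

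There is an invariant function $v:U'\to\C$ which vanishes on $\widehat L$ and whose differential along $L$ is dual to the first two framing vectors. Indeed, this 1-jet annihilates the $V_j$, so it is realized by an invariant function near each orbit, and we patch with an invariant partition of unity. By Step 1, $v$ is a submersion on each stratum. Near $C$ it has two branches $v_1,v_2$, and by self-transversality $(v_1,v_2)$ is a submersion on each stratum too.

{\it Step 3: the new circle.} Near $C$ choose an invariant Ehresmann connection for $(v_1,v_2)$ whose horizontal vectors annihilate $h_i-h_j$ near $X_i\cap X_j$. Such connections exist locally by Step 2, and they can be patched. Radial parallel transport identifies a neighbourhood of $C$ with a $D^2\times D^2$-bundle over $\{v_1=v_2=0\}$. This product structure gives a connection for $v$ near $p^{-1}(C)\cap\widehat L$. Extend it to a connection on $U'$ with the same invariance properties. Radial transport now identifies $U'$ with a neighbourhood of $\Sigma=\{v=0\}$ in $\Sigma\times\C$.

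Let the new circle rotate the factor $\C$. It commutes with the old local torus actions and preserves the differences of the active $h_i$. Near $C$ its two branches commute, and each preserves the function $v$ of the other. By Remark (iv), applied first along $\{v_1=v_2=0\}$ and then along $\Sigma$, we deform the stable complex structure invariantly until it is a product in these coordinates. It is then invariant under both branches of the new circle as well.

{\it Step 4: the new function.} Choose two functions $\psi,b:U'\to[0,1]$ with compact support. The function $\psi$ is invariant under the old tori and equals $1$ near $\widehat L$. The function $b$ is supported in $U''$ and equals $1$ near $L$. We take both to be constant in the direction of $v$ near $\Sigma$, and in the directions of $(v_1,v_2)$ near $\{v_1=v_2=0\}$. Let $\beta:\R\to[0,1]$ be supported in $(\frac12,2)$ and equal to $1$ near $1$, and put $g=\psi\,\beta(|v|/\e)$. For small $\e$, both $g$ and $b$ are invariant under the new circle on $\{g>0\}$, and under both of its branches where two sheets of $\{g>0\}$ overlap.

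Let $\bar h$ be a regularized maximum of the old $h_i$. We take it within $\frac14$ of the true maximum, and so close to it that near $X_i$ the function $\bar h-h_i$ depends only on those differences $h_j-h_i$ which are preserved by the circles above. Let $\kappa:[0,1]\to[0,1]$ vanish on $[0,\frac34]$, with $\kappa(1)=1$. Add the sheet $\{g>0\}\subset U'$ to $U$, with the function
$$h'=\bar h-1+2g+\kappa(g)\,b .$$

We check the definition. The new sheet is active only where $g\ge\frac38$. Where it is active together with an old one we have $g\le\frac58$, so the term containing $b$ vanishes nearby, and $h'-h_i$ is invariant under all the active circles. Where two new branches are active and no old sheet is, the difference of their functions is invariant under the two new circles. The torus generated by the active circles acts freely, because each new circle rotates its own nonzero coordinate $v$ and the others fix it.

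Near $L\times\{|v|=\e\}\subset U''$ we have $h'=\bar h+2$. Any other branch over the same point lies outside $U''$, so there $b=0$ and $h'\le\bar h+1$. Thus only one point is active over a set of the form $L\times D^{c-2}\times(\text{an annulus})$. This is the required embedding.
\end{proof}

\subsection{Pairs of Surgeries}
A single surgery changes the Euler characteristic, which is zero on a manifold with a graph structure. We therefore do surgeries in pairs, using Asimov's fundamental lemma \cite{As}: two handles of indices $j\ge1$ and $j+1$, attached along disjoint spheres in a connected boundary, amount to one round handle $S^1\times D^j\times D^c$ attached along $S^1\times S^{j-1}\times D^c$. The attaching region lies near the two spheres and an arc joining them.

\begin{proposition}\label{P:round}
Let $X^{2n}$ be a closed connected $B$-manifold with a compatible $r$-coloured graph structure. Let $\mc W$ be a $B$-bordism from $X$ to $X'$ made of equally many handles of indices $j$ and $j+1$, all attached along disjoint spheres in $X$. Suppose that $2\le j\le n$ and $r+2\le2n-j$. Then $X'$ has a compatible graph structure, which is $(r+1)$-coloured if $j<n$.
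\end{proposition}

\begin{proof}
By Asimov's lemma, $\mc W$ consists of round handles attached along a framed submanifold $L$ of codimension $c=2n-j$, which is a disjoint union of copies of $S^1\times S^{j-1}$. By Lemma \ref{L:engulf} we may suppose that they are attached along $L\times\frac14D^{c-1}\times(\text{an arc})$, inside a region $L\times D^{c-1}\times S^1$ on which the only active circle rotates the last factor.

On this region there is another circle, which rotates the factor $S^1$ of $L$ and extends over the round handles. The standard parallelization of a round handle is invariant under it. As $SO/U$ is simply connected, the stable complex structure of the handle is homotopic to a constant one. Restrict this homotopy to $L$, extend it invariantly in the last factor, and cut it off towards $\partial D^{c-1}$. The structure is then invariant under both circles on $L\times\frac34D^{c-1}\times S^1$, and under the second circle on the handles.

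Add the interior of $L\times\frac34D^{c-1}\times S^1$ to $U$, with the second circle. Give it the function of the active sheet plus $\frac14-|y|^2$, where $y\in D^{c-1}$. Now only this circle is active near the attaching region, and the surgery is equivariant for it. So the graph structure extends over $X'$. If $j<n$, the last sheet is active together with colour $r+1$ only, and we may give it colour $1$.
\end{proof}

\section{The Bordism Theorem}\label{S:bordism}

Proposition \ref{P:low} brings us to a manifold that agrees with the desired one in low dimensions. Two applications of Proposition \ref{P:round} then reach the desired manifold itself. We follow a given bordism handle by handle, so no surgery obstruction or Whitehead torsion arises.

\begin{theorem}\label{T:bordism}
Let $M$ be a closed $B$-manifold of dimension $2n\ge10$ with $\chi(M)=0$, such that $M\to B$ is $(n-1)$-connected. If $M$ is $B$-bordant to a manifold with a compatible free circle action, then $M$ admits a generalized complex structure.
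\end{theorem}

\begin{proof}
By Proposition \ref{P:low} there is a $B$-bordism $\mc W$ from $X$ to $M$, where $X$ has a compatible 2-coloured graph structure and $X\to B$ is $(n-1)$-connected. After surgery on its interior, $\mc W\to B$ is $n$-connected. Then $(\mc W,X)$ and $(\mc W,M)$ are both $(n-1)$-connected. By handle trading \cite{Wa2}, $\mc W$ is built on $X$ with handles of indices $n$ and $n+1$ only. Since $\chi(X)=0=\chi(M)$, there are equally many of each, say $l$.

The $(n+1)$-handles may run over the $n$-handles, so we cannot pair them with each other. Instead, introduce $l$ cancelling pairs of handles of indices $n-1$ and $n$, in a ball of $X$ which all other handles avoid. First attach the new $(n-1)$-handles and the old $n$-handles. Their attaching spheres are disjoint, so Proposition \ref{P:round} with $j=n-1$ and $r=2$ gives a compatible 3-coloured graph structure on the upper boundary. Then attach the new $n$-handles and the old $(n+1)$-handles. Their attaching spheres are again disjoint, and Proposition \ref{P:round} applies with $j=n$ and $r=3$ because $n\ge5$.

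The final boundary is $M$. It has a compatible graph structure, so it is generalized complex by Theorem \ref{T:graph}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $B$ be the trace of the surgeries and $\zeta$ its tangent bundle. It is built on $M$ with handles of index at least $n$, so $M\to B$ is $(n-1)$-connected and Theorem \ref{T:bordism} applies.
\end{proof}

\begin{example}
Let $M_0$ be closed, connected and stably complex, and let $k\ge2$. Suppose that $M=M_0\times S^k$ has even dimension at least ten and that $\chi(M)=0$. Then $M$ is generalized complex. Indeed, let $P$ be $D^k\times S^1$ with an open ball removed. It has the framing of $D^k\times S^1$, which is invariant on $S^{k-1}\times S^1$, and it retracts onto its other boundary component $S^k$. So $M_0\times P$ is a bordism over $B=M$ from $M_0\times S^{k-1}\times S^1$ to $M$. No integrable structure on $M_0$ is assumed.
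\end{example}

\begin{example}
Take for $B$ a stably complex circle bundle of even dimension at least ten. Theorem \ref{T:bordism} applies to every manifold with a homotopy equivalence to $B$ of trivial normal invariant. In particular the smooth fake tori produced by Wall's realization theorem \cite{Wa3} are generalized complex in these dimensions.
\end{example}

\section{Rational Homotopy Types}\label{S:rational}

To realize a rational homotopy type we first need a circle bundle that maps to it with nonzero degree. We find one in the free loop space, by an argument with minimal models that is close in spirit to the dilations of Seidel and Solomon \cite{SS}. In this section $B$ is a simply connected finite complex whose rational cohomology satisfies Poincar\'e duality in dimension $2n$, and $\zeta$ is trivial.

\begin{definition}
The space $B$ is {\it flexible} if its rationalization has a self-map that acts on $H^{2n}$ by a number other than $0,\pm1$.
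\end{definition}

Formal spaces are flexible, because the grading automorphisms of their cohomology are realized by maps \cite{Su}. So are homogeneous spaces \cite{Am}. Inflexible simply connected manifolds do exist; see \cite{CL}.

\begin{lemma}\label{L:loop}
If $B$ is flexible, there is a closed stably framed manifold $Y^{2n-1}$ with a map $S^1\times Y\to B$ of nonzero degree.
\end{lemma}

\begin{proof}
Let $(\Lambda V,d)$ be the minimal model of $B$ and let the cocycle $c$ generate $H^{2n}$. The automorphisms of $(\Lambda V^{\le2n},d)$ form a linear algebraic group, which acts on $[c]$ by a character. A self-map of nonzero degree is an equivalence, by Poincar\'e duality. So the character has infinite image, and its differential is nonzero. That is, $\Lambda V^{\le2n}$ has a derivation $\theta$ of degree zero which commutes with $d$ and has $[\theta c]\ne0$.

The free loop space $LB$ has the model $\Lambda V\otimes\Lambda sV$, where $s$ is a derivation of degree $-1$ with $ds=-sd$. Pulling back by the evaluation map $S^1\times LB\to B$ and integrating over $S^1$ sends $[c]$ to $[sc]$ \cite{VS,VB}. On $\Lambda V^{\le2n}\otimes\Lambda sV^{\le2n}$ define a derivation $\iota$ by $\iota v=0$ and $\iota sv=\theta v$. Then $\iota s=\theta$ on $\Lambda V^{\le2n}$, and $\iota d=-d\iota$, as one checks on generators. If $sc=dx$, then $x$ lies in this subalgebra for reasons of degree, and $\theta c=-d\iota x$ is exact. Hence $[sc]\ne0$. By Serre's theorem the rational homology of $LB$ is spanned by stably framed manifolds, so there is one, $Y\to LB$, on which $[sc]$ is nonzero.
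\end{proof}

\begin{theorem}\label{T:rational}
Let $2n\ge8$. If $B$ is flexible and $H^\bullet(B;\Q)$ is split with zero Euler characteristic, then $B$ is rationally homotopy equivalent to a closed simply connected parallelizable generalized complex manifold.
\end{theorem}

\begin{proof}
By Lemma \ref{L:loop} and Proposition \ref{P:low} there is a stably framed manifold $X$ with a compatible 2-coloured graph structure and an $(n-1)$-connected map $f:X\to B$ of nonzero degree. Let $K_j$ be the kernel of $f$ on rational homology in degree $j$. It is an orthogonal complement to $H_j(B;\Q)$ and satisfies Poincar\'e duality, so $K_j=0$ unless $|j-n|\le1$. Put $l=\dim K_{n-1}=\dim K_{n+1}$. As $\chi(X)=0=\chi(B)$, we have $\dim K_n=2l$. The intersection form of $X$ is split, since $X$ is stably parallelizable. By Witt cancellation $K_n$ has a Lagrangian subspace.

The homotopy fibre of $f$ is $(n-2)$-connected and $B$ is simply connected. By the Hurewicz theorem and the Serre spectral sequence, $\pi_{j+1}(f)\otimes\Q\to K_j$ is onto for $j=n-1$ and $j=n$. Choose $l$ elements of $\pi_{n+1}(f)$ which give a basis of the Lagrangian. After doubling them, their self-intersection invariants vanish too. They are then represented by disjoint framed embedded $n$-spheres, on which we can do surgery over $B$ \cite[\S5]{Wa3}. By general position a basis of $K_{n-1}$ is represented in the same way by $l$ framed $(n-1)$-spheres, disjoint from each other and from the $n$-spheres.

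Let $M$ be the result of these $2l$ surgeries. Proposition \ref{P:round} applies with $j=n$ and $r=2$, because $n\ge4$. So $M$ has a compatible graph structure and is generalized complex by Theorem \ref{T:graph}. It is simply connected and stably parallelizable with $\chi(M)=0$, hence parallelizable.

The spheres are rationally independent. So the surgeries on the $(n-1)$-spheres lower $b_{n-1}$ and $b_{n+1}$ by $l$, those on the $n$-spheres lower $b_n$ by $2l$, and no other Betti number changes. Thus $M$ has the Betti numbers of $B$. The map $M\to B$ has nonzero degree, so it is injective on rational cohomology, and is therefore a rational equivalence.
\end{proof}

\begin{proof}[Proof of Theorem B]
The Euler characteristic and the signature are combinations of Chern numbers, and a unimodular form of signature zero is split over $\Q$. So (1) implies (2).

Conversely, let $B$ be a formal simply connected finite complex with rational cohomology $A$. It is flexible, so Theorem \ref{T:rational} gives a parallelizable generalized complex manifold $M$ with cohomology $A$. We must check that the Chern numbers of its generalized complex structure vanish, and not only those of the parallelization.

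In the proof of Theorem \ref{T:graph} we have $TM=\langle R,W\rangle\oplus H$. The complex structure of $H$ is stably the one we started from, because $H\oplus\C\cong\xi$ by \eqref{E:log}. In the present case it is stably trivial. Our pure form is $\rho=Fe^{\Omega+i\tau}$, and this expression is a nonzero pure form for every $\tau$ and every small $t\ge0$: its component of degree $|I|$ or $|I|+1$ is nonzero for $t>0$, and we only use such $t$. So the Chern classes depend only on the following data. Let $\mc K$ be the space of pairs $(z,\lambda)$ for which the $\lambda_j$ with $z_j=0$ are independent. The structure on $M$ is induced from a $U(n-1)$-equivariant family of linear generalized complex structures over a compact part of $\mc K$, by a section of the associated bundle. Its Chern classes are therefore pulled back from $H^\bullet_{U(n-1)}(\mc K)$, the compact parts $\mc K_\eta$ exhausting $\mc K$ and the families for different small $t$ being homotopic.

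Choose $\e$ small, and let $\mc H\to D$ be the space of complex hyperplanes of $\xi_x$ containing $\xi_x\cap T_xZ_k$, for $x\in Z_k$. By Lemma \ref{L:limit} and the proof of Theorem \ref{T:graph}, the classifying map of this section factors up to homotopy through the circle bundle of $E$ over $\mc H$, equivariantly for the circle that acts on $(z_j,\lambda_j)$ with weight $w_j$. That circle multiplies $\rho$ by a scalar, so it preserves the linear structures. Hence the Chern classes of $M$ are pulled back from $\mc H$. The part of $\mc H$ over $Z_k$ is a $\C P^{k-1}$-bundle of dimension $2(n-k)+1+2(k-1)=2n-1$. So $H^{2n}(\mc H)=0$ and all Chern numbers vanish.
\end{proof}

\begin{example}
The connected sum of $(S^2)^4$ with eight copies of $S^3\times S^5$ has zero Euler characteristic and signature. Its cohomology ring is therefore that of a simply connected generalized complex 8-manifold $M$. No class on $M$ has the Lefschetz property, so $M$ is not K\"ahler. Nor is $M$ a circle bundle: by the Gysin sequence every class of degree two would come from the base, whereas $M$ has one with nonzero fourth power.

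Similarly, the connected sum of $(S^4)^3$ with four copies of $S^5\times S^7$ gives a generalized complex 12-manifold with $b_1=b_2=b_3=0$, which cannot be symplectic.
\end{example}

\vskip6pt\noindent
{\sc Open problem}: {\it Does Theorem A hold for surgeries of codimension at least three, and can the condition $\chi=0$ be replaced by the existence of an almost complex structure?}

\end{document}
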